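\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\pf}{\noindent{\bf Proof}. }
\newcommand{\qed}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{H\"older continuity and large deviations for quasilinear SPDEs with rough gradient-dependent noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the scalar quasilinear equation
$$du=\big[\nabla\cdot a(t,x,u,\nabla u)+f(t,x,u,\nabla u)\big]dt+\varepsilon g(t,x,u,\nabla u)\,dW$$
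on a torus of any dimension. The flux $a$ is of $p$-Laplace type with $p\ge2$, the coefficients are only measurable in $(t,x)$, and the noise may depend on $\nabla u$ as strongly as stochastic parabolicity allows.

We prove a De Giorgi--Nash theorem for such equations: solutions are H\"older continuous, with a deterministic exponent and with moment bounds. For $p=2$ this answers the question of H\"older continuity for parabolic SPDEs with bounded measurable transport noise. For $p>2$ it is a stochastic version of DiBenedetto's theorem.

We then show that continuity of the solutions can replace the local monotonicity of the coefficients. This yields global well-posedness and a small noise large deviation principle in a H\"older topology. The results cover convection diffusion equations and $p$-Laplace equations with solution-dependent coefficients and nonlinear gradient noise.
\end{abstract}

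\tableofcontents

\section{Introduction}

Let $\T^d=\R^d/\mathbb Z^d$, fix $T>0$ and put $Q_T=[0,T]\times\T^d$. Let $W$ be a cylindrical Wiener process on a separable Hilbert space $U$, defined on a filtered probability space $(\Omega,\F,\F_t,P)$ satisfying the usual conditions. The subject of this paper is the equation
\begin{equation}\label{spde}
\begin{cases}
du^\varepsilon=\big[\nabla\cdot a(t,x,u^\varepsilon,\nabla u^\varepsilon)+f(t,x,u^\varepsilon,\nabla u^\varepsilon)\big]dt+\varepsilon g(t,x,u^\varepsilon,\nabla u^\varepsilon)\,dW,\\
u^\varepsilon(0)=u_0,
\end{cases}
\end{equation}
where $a$, $f$ and $g$ take values in $\R^d$, $\R$ and $U$. The flux $a$ grows like $|\nabla u|^{p-1}$ for some $p\ge2$. The noise coefficient may grow like $|\nabla u|^{p/2}$, so that it enters the energy balance at the same order as the diffusion.

The variational approach to such equations rests on monotonicity \cite{KR,LR}. R\"ockner, Shang and Zhang \cite{RSZ} proved well-posedness for fully local monotone coefficients. Pan, Shang, Zhai and Zhang \cite{PSZZ} established the large deviation principle (LDP) in that framework, with noise that may depend on the gradient. Theewis and Veraar \cite{TV} proved the LDP in the critical variational setting of \cite{AV}, which needs no compact embedding. Theewis \cite{Th} replaced coercivity there by well-posedness and a priori estimates.

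These frameworks do not reach the basic quasilinear case, in which the leading coefficient depends on the solution. The difference of two solutions $u,v$ then produces the term
\begin{equation}\label{bad}
\int|u-v|^2|\nabla v|^p\,dx,
\end{equation}
which the energy norms do not control. Thus local monotonicity fails already for $\nabla\cdot(a(u)\nabla u)$, as is noted in \cite[Section 5]{PSZZ}. One can use $L^1$ methods instead when the noise does not involve the gradient \cite{HZ,DZZ}, or when it has conservative form \cite{FG}. They do not apply to a general coefficient $g(u,\nabla u)$.

For deterministic equations, the way past (\ref{bad}) is the H\"older estimate of De Giorgi \cite{DeG} and Nash \cite{N}, extended to $p>2$ by DiBenedetto \cite{DiB}. Its stochastic counterpart has been an open problem even for the linear equation
\begin{equation}\label{linear}
du=\nabla\cdot(a\nabla u)\,dt+\sum_k\sigma_k\cdot\nabla u\,dW^k
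\end{equation}
with bounded measurable $a$ and $\sigma$. Boundedness of solutions was proved in \cite{DMS,DG1}. H\"older continuity was proved in \cite{DMH,HWW} for noise without gradient terms. Dareiotis and Gerencs\'er \cite{DG2} obtained a weak Harnack inequality for (\ref{linear}) and deduced almost sure continuity at each fixed point. Agresti, Sauerbrey and Veraar \cite{ASV} proved H\"older continuity when $\sigma$ is sufficiently smooth in space, by removing the noise with a stochastic flow, and applied it to quasilinear equations. Such a flow is not available for rough $\sigma$ or for noise that is nonlinear in $\nabla u$.

In Part A we prove the H\"older estimate for every $p\ge2$, assuming only stochastic parabolicity and growth bounds (Theorem \ref{holder}). To our knowledge this is new for (\ref{linear}), and also for the $p$-Laplace equation with gradient noise. In Part B we deduce that (\ref{spde}) is globally well-posed and satisfies the LDP (Theorems \ref{wp} and \ref{ldp}). Well-posedness does not require the noise to be small. The LDP holds in a H\"older norm and in $L^p([0,T],W^{1,p})$ simultaneously.

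We describe the two arguments. The classical proofs iterate over nested space-time cylinders. This is awkward for SPDEs, because an estimate on a large cylinder depends on the noise inside all the smaller ones. We work instead with one time slice at a time, and measure the oscillation by a weighted exponential integral over the whole space. By It\^o's formula this integral is essentially a supermartingale. One step of the iteration then involves only the noise between two consecutive slices, and it reduces a high moment of the oscillation by a prescribed power of the ratio of scales. The steps can be multiplied by conditioning, and the resulting decay is fast enough for a union bound over all cylinders. No supremum estimate or Harnack inequality is needed. The ingredients come from the deterministic theory: De Giorgi's estimate for level sets, exponential and logarithmic test functions \cite{Mo}, exponential weights \cite{Ar}, intrinsic scaling \cite{DiB}, and oscillation bounds with growing tails as in \cite{Si}.

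In Part B we multiply $|u-v|^2$ by a convex function of the local oscillations of $u$ and $v$. The dissipation of this factor absorbs (\ref{bad}). This adapts a device of Ladyzhenskaya and Ural'tseva \cite{LSU}. It gives a single stability lemma, which we use for existence, for uniqueness and for the LDP.

Section 2 recalls the criterion for the LDP. Parts A and B are Sections 3 and 4, and Section 5 contains examples. Functions on $\T^d$ are identified with periodic functions on $\R^d$. The symbol $|\cdot|$ also denotes the norm of $U$, and $gh$ means $(g,h)_U$. We write $[\,\cdot\,]_{C^\beta}$ for the H\"older seminorm. The value of a constant $C$ may change between occurrences.

\section{Large Deviation Principle}

Let $\mathcal E$ be a Polish space with metric $\rho_{\mathcal E}$, and let $I:\mathcal E\to[0,\infty]$ have compact sublevel sets.

\begin{definition}
Random variables $\{X^\varepsilon\}$ in $\mathcal E$ satisfy the LDP with rate function $I$ if, for all open sets $O$ and closed sets $F$,
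$$\liminf_{\varepsilon\to0}\varepsilon^2\log P(X^\varepsilon\in O)\ge-\inf_OI,\qquad \limsup_{\varepsilon\to0}\varepsilon^2\log P(X^\varepsilon\in F)\le-\inf_FI.$$
\end{definition}

Let $S_N=\{h\in L^2([0,T],U):\int_0^T|h|^2dt\le N\}$, and let $\mathcal A_N$ be the set of predictable processes with paths in $S_N$. We regard $W$ as a continuous process in a Hilbert space $U_1$ such that $U\subset U_1$ is Hilbert--Schmidt. We use the form of the Budhiraja--Dupuis criterion \cite{BD} given in \cite{MSZ}; see also \cite[Theorem 2.3]{PSZZ}.

\begin{theorem}\label{criterion}
Let $\mathcal G^\varepsilon,\mathcal G^0:C([0,T],U_1)\to\mathcal E$ be measurable. Suppose that for every $N<\infty$:
\begin{itemize}
\item[(a)] if $h^\varepsilon\in\mathcal A_N$, then $\rho_{\mathcal E}\big(\mathcal G^\varepsilon(W+\varepsilon^{-1}\int_0^\cdot h^\varepsilon),\,\mathcal G^0(\int_0^\cdot h^\varepsilon)\big)\to0$ in probability as $\varepsilon\to0$;
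\item[(b)] if $h_j\in S_N$ and $h_j\to h$ weakly, then $\mathcal G^0(\int_0^\cdot h_j)\to\mathcal G^0(\int_0^\cdot h)$ in $\mathcal E$.
\end{itemize}
Then $\mathcal G^\varepsilon(W)$ satisfies the LDP with $I(v)=\inf\{\frac12\int_0^T|h|^2dt:\ v=\mathcal G^0(\int_0^\cdot h)\}$.
\end{theorem}

\section{Part A}

\subsection{Hypotheses and Main Results}

Let $p\ge2$. Let $u$ be an adapted process with paths in $C([0,T],L^2(\T^d))\cap L^p([0,T],W^{1,p}(\T^d))$ such that, in the sense of distributions,
\begin{equation}\label{gen}
du=(\nabla\cdot A+F)\,dt+B\,dW,\qquad u(0)=u_0.
\end{equation}
Here $u_0$ is deterministic, and $A$, $F$, $B$ are predictable random fields with values in $\R^d$, $\R$, $U$. They are related to $u$ only through the following inequalities, which are assumed to hold a.e. on $\Omega\times Q_T$ with constants $\lambda,K>0$ and $\mu\ge1$.
\begin{itemize}
\item[{\bf(H1)}] (Stochastic parabolicity) $\ A\cdot\nabla u-\frac12|B|^2\ge\lambda|\nabla u|^p-\mu^p$.
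\item[{\bf(H2)}] (Growth) $\ |A|\le K(\mu+|\nabla u|)^{p-1}$ and $|F|\le\zeta(t)(\mu+|\nabla u|)^{p/2}$, where $\zeta$ is a predictable process with $\int_0^T\zeta^2dt\le N$ a.s.
\end{itemize}

\begin{theorem}\label{holder}
There is $n_0=n_0(d,p,\lambda,K)$ with the following property. Assume (H1) and (H2), and assume one of the following:
\begin{itemize}
\item[(i)] $u_0\in L^\infty(\T^d)$, $\ 0<t_*<T$ and $n\ge n_0$;
\item[(ii)] $u_0\in C^{\beta_0}(\T^d)$ with $\beta_0\in(0,1]$, $\ t_*=0$ and $n\ge n_0/\beta_0$.
\end{itemize}
Then $u$ is almost surely H\"older continuous on $[t_*,T]\times\T^d$, and
$$E\,[u]^n_{C^{1/(2n)}([t_*,T]\times\T^d)}\le C\big(1+\|u_0\|^2+\mu^{p/2}\big)^{n+1}.$$
Here $\|u_0\|$ is the norm in $L^\infty$ or in $C^{\beta_0}$, respectively, and $C$ depends only on $d,p,\lambda,K,n,N,T,t_*$.
\end{theorem}

The exponent does not depend on $N$ or $\mu$, which will matter in Part B. Subsection 3.2 contains the only use of the equation. Subsection 3.3 proves one step of the iteration, and Subsection 3.4 completes the proof.

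\subsection{An exponential energy inequality}

\begin{lemma}\label{energy}
There are $c_0,C_0>0$, depending only on $p,\lambda,K$, such that the following holds. Let $\ell,\kappa>0$ and $c\in\R$. Let $\Psi>0$ be integrable and Lipschitz on $\R^d$, with $|\nabla\Psi|\le\kappa\Psi$. Put
$$Z_t=\int_{\R^d}\cosh\Big(\frac{u-c}\ell\Big)\Psi\,dx,\qquad D_t=\exp\Big(-C_0\int_0^t\zeta^2ds\Big).$$
Then $Z$ is finite and continuous, and for some continuous local martingale $\mathsf M$,
$$d(D_tZ_t)+\frac{c_0D_t}{\ell^2}\int_{\R^d}\cosh\Big(\frac{u-c}\ell\Big)|\nabla u|^p\Psi\,dx\,dt\le\frac{C_0(\mu^p+\kappa^p\ell^p)}{\ell^2}D_tZ_t\,dt+d\mathsf M_t.$$
\end{lemma}

\pf Put $G=\mu+|\nabla u|$ and $\lambda_1=2^{1-p}\lambda$. By (H1) and (H2),
$$A\cdot\nabla u-\tfrac12|B|^2\ge\lambda_1G^p-C\mu^p,\qquad|B|^2\le CG^p.$$
The periodization of $\Psi$ is Lipschitz on $\T^d$. If $\Phi\in C^2(\R)$ has bounded second derivative, mollification in $x$ gives It\^o's formula
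\begin{align}\label{ito}
d\int\Phi(u)\Psi={}&-\int\Phi''(u)\big(A\cdot\nabla u-\tfrac12|B|^2\big)\Psi\,dt+\int\Phi'(u)(F\Psi-A\cdot\nabla\Psi)\,dt\nonumber\\
&+\Big(\int\Phi'(u)B\Psi\Big)dW.
\end{align}

We first extend (\ref{ito}) to the hyperbolic cosine. Let $b>0$, and define $\Phi_j$ by $\Phi_j(0)=1$, $\Phi_j'(0)=0$ and $\Phi_j''(\xi)=b^2\cosh(b\min(|\xi|,j))$. Then $\Phi_j''\le b^2\Phi_j$ and $\Phi_j'^2\le2\Phi_j\Phi_j''$. Use (\ref{ito}) on $\T^d$ with the weight $1$. By Young's inequality, the drift of $\int\Phi_j(u)$ is at most
$$-\frac{\lambda_1}2\int\Phi_j''(u)G^p+C_{b,\mu}(1+\zeta^2)\int\Phi_j(u).$$
Since $u_0$ is bounded, the maximal inequality for nonnegative supermartingales and Fatou's lemma show that
$$\sup_t\int_{\T^d}\cosh(bu)+\int_{Q_T}\cosh(bu)G^p<\infty\quad\text{a.s., for every }b.$$
Hence dominated convergence gives (\ref{ito}) for $\Phi(\xi)=\cosh((\xi-c)/\ell)$.

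For this function, $\Phi''=\ell^{-2}\Phi$ and $|\Phi'|\le\ell^{-1}\Phi$. The drift in (\ref{ito}) is therefore at most
$$\ell^{-2}\int\Phi(u)\Psi\big[-\lambda_1G^p+C\mu^p+K\kappa\ell G^{p-1}+\ell\zeta G^{p/2}\big].$$
By Young's inequality the bracket is at most $-\frac{\lambda_1}2G^p+C_0(\mu^p+\kappa^p\ell^p+\ell^2\zeta^2)$. Multiplication by $D_t$ removes the last term.\qed

\subsection{The proof of the main result: part one}

Set
$$\gamma=p(d+5),\qquad m=32(\gamma+d+1).$$
We shall choose first a small $\theta\in(0,1/2]$ and then a large $q\ge2m$. They determine
$$\alpha=\frac mq,\qquad L=\frac m2\log\frac1\theta,\qquad\delta=\frac L{2q},\qquad\psi(y)=\max(1,|y|)^\alpha.$$
Note that $L\ge1$. Since $\alpha\le1/2$ and $(\rho^\alpha-1)/\alpha$ increases with $\alpha$,
\begin{equation}\label{psi}
|\nabla(q\psi)|\le m,\qquad m\log^+|y|\le q(\psi(y)-1)\le2m\sqrt{|y|},\qquad\int_{\R^d}e^{-q\psi/2}\le Ce^{-q/2}.
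\end{equation}

Fix $x_0\in\T^d$. We call a triple $(\ell,r,c)\in(0,\infty)^2\times\R$ \emph{admissible at time $t$} if
\begin{equation}\label{adm}
\mu r\le\ell\qquad\text{and}\qquad\int_{\R^d}\exp\Big(\frac{|u(t,x_0+ry)-c|}\ell-q\psi(y)\Big)dy\le1.
\end{equation}
This is an integral version of the bound $|u-c|\le q\ell$ on $B_r(x_0)$, with slow growth outside the ball. The \emph{duration} of the triple is $s=r^p\ell^{2-p}$. Its \emph{successors} are the countably many triples
$$\big(\xi\ell,\ \theta\xi^{1-2/p}r,\ c'\big),\qquad\xi\in\Big\{\frac1{1+\delta}\Big\}\cup\Big\{1+\frac jq:j=1,2,\dots\Big\},\qquad c'\in\{c,\ c-L\ell,\ c+L\ell\}.$$
Each successor has duration $\theta^ps$. If $\delta\le1$, it inherits the first condition in (\ref{adm}).

\begin{proposition}\label{step}
There are $\theta$ and $q_0$, depending only on $d,p,\lambda,K$, such that the following holds for $q\ge q_0$. Let $(\ell,r,c)$ have duration $s$, let $t+s\le T$, and put $t'=t+(1-\theta^p)s$. Let $\Xi$ be the least $\xi$ for which some successor is admissible at time $t'$. On the event that $(\ell,r,c)$ is admissible at time $t$, the variable $\Xi$ is finite and
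$$E\Big[\frac{D_{t'}}{D_t}\,\Xi^{q/8}\,\Big|\,\F_t\Big]\le\theta^\gamma.$$
\end{proposition}

\pf In this proof $C$ depends only on $d,p,\lambda,K$, while $C_L$ may also depend on $L$. Neither depends on $q$. We take $q$ large in terms of $L$. In particular we assume $q\ge4L$, $\delta\le1/(2d)$ and $\delta L\le1$.

\smallskip
\emph{Step 1: Normalization.} It suffices to bound the expectation under $P(\,\cdot\,|\Omega')$, where $\Omega'\in\F_t$ is any event of positive probability on which the triple is admissible. We denote this measure again by $P$. For $\tau\in[0,1]$ put
$$v_\tau(y)=\frac{u(t+s\tau,x_0+ry)-c}\ell,\qquad\tilde D_\tau=\frac{D_{t+s\tau}}{D_t},\qquad\tau_1=1-\theta^p.$$
Let $0<b\le2$, $\tilde c\in\R$ and $|\nabla\Psi|\le2m\Psi$, and put $Z_\tau=\int\cosh(b(v_\tau-\tilde c))\Psi\,dy$. Apply Lemma \ref{energy} with $\ell/b$ in place of $\ell$ and with $\kappa=2m/r$. Since $s=r^p\ell^{2-p}$ and $\mu r\le\ell$, we obtain
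\begin{equation}\label{norm}
d(\tilde D_\tau Z_\tau)+c_0b^2\tilde D_\tau\int\cosh(b(v_\tau-\tilde c))|\nabla v_\tau|^p\Psi\,dy\,d\tau\le Cb^{2-p}\tilde D_\tau Z_\tau\,d\tau+d\mathsf M_\tau.
\end{equation}
In particular, $e^{-C\tau}\tilde D_\tau Z_\tau$ is a nonnegative local supermartingale when $1\le b\le2$. Define
$$\varphi_\tau=\exp(|v_\tau|-q\psi),\qquad I_\tau=\int\varphi_\tau(1+|\nabla v_\tau|^p)\,dy.$$
Admissibility says that $\int\varphi_0\le1$. Taking $b=1$, $\tilde c=0$ and $\Psi=e^{-q\psi}$ in (\ref{norm}) gives, for all $\tau\le1$ and $z>0$,
\begin{equation}\label{basic}
E\Big[\tilde D_\tau\int\varphi_\tau\Big]\le C,\qquad E\int_0^1\tilde D_\tau I_\tau\,d\tau\le C,\qquad P\Big(\sup_{\tau\le1}\tilde D_\tau\int\varphi_\tau>z\Big)\le\frac Cz.
\end{equation}

\smallskip
\emph{Step 2: The oscillation cannot grow much.} Write $v=v_{\tau_1}$, $\varphi=\varphi_{\tau_1}$ and $S=2\theta^{-d}(1+\int\varphi)$. Let $\xi\ge1+4q^{-1}\log S$ and $\rho=\theta\xi^{1-2/p}$. Then $\theta\le\rho\le\xi$, so $\psi(\rho y)\le\xi^{1/2}\psi(y)$. Using $|v|=\log\varphi+q\psi$ and $1-\xi^{-1/2}\ge\frac12(1-\xi^{-1})$, we find
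\begin{align*}
\frac{|v(\rho y)|}\xi-q\psi(y)&\le\frac1\xi\log\varphi(\rho y)-q(1-\xi^{-1/2})\psi(y)\\
&\le\frac1\xi\log\frac{\varphi(\rho y)}S+\Big(1-\frac1\xi\Big)\Big(\frac{\log S}{\xi-1}-\frac q2\psi(y)\Big).
\end{align*}
By convexity of the exponential and (\ref{psi}),
$$\int\exp\Big(\frac{|v(\rho y)|}\xi-q\psi(y)\Big)dy\le\frac{\theta^{-d}}S\int\varphi+e^{q/4}\int e^{-q\psi/2}\le\frac12+Ce^{-q/4}\le1.$$
So a successor with such a $\xi$ and with $c'=c$ is admissible. It follows that $\Xi\le1+q^{-1}(1+4\log S)$, and hence $\Xi^{q/4}\le2S$. By (\ref{basic}),
\begin{equation}\label{crude}
E\big[\tilde D_{\tau_1}\Xi^{q/4}\big]\le C\theta^{-d}.
\end{equation}

\smallskip
\emph{Step 3: At a typical time, one of the two extreme level sets is small.} Let $R=4L$ and
$$E^\pm_\tau=\{y\in B_R:\ \pm v_\tau(y)\ge q-2L\},\qquad e_\tau=\min(|E_\tau^+|,|E_\tau^-|).$$
Let $0<b\le1$. By (\ref{psi}), $e^{-|y|}\le Ce^{q-q\psi}$. Jensen's inequality then gives
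$$\int\cosh(bv_\tau)e^{-|y|}dy\le C\Big(e^q\int\varphi_\tau\Big)^b.$$
By (\ref{basic}), the left side multiplied by $\tilde D_\tau$ has expectation at most $Ce^{bq}$. We insert this bound on the right of (\ref{norm}), with $\Psi=e^{-|y|}$ and $\tilde c=0$. Because $p\ge2$, we have $b^{2-p}\ge1$, so the initial value obeys the same bound as that term. Thus
\begin{equation}\label{layers}
E\int_0^1\tilde D_\tau\int_{B_R}b^pe^{b(|v_\tau|-q)}|\nabla v_\tau|^p\,dy\,d\tau\le C_L,\qquad0<b\le1.
\end{equation}

Define
$$\Theta(z)=\log\frac q{\max(q-z_+,\,2L)}.$$
This function equals $0$ for $z\le0$ and $\log(q/2L)$ for $z\ge q-2L$. In between, $\Theta'(z)=(q-z)^{-1}$. For each such $z$ there is a power of two $b\in[1/q,1]$ with $1\le b(q-z)\le2$, and then $\Theta'(z)^p\le e^2b^pe^{b(z-q)}$. Summing (\ref{layers}) over these at most $1+\log_2q$ values of $b$ gives
$$E\int_0^1\tilde D_\tau\int_{B_R}|\nabla\Theta(\pm v_\tau)|^p\,dy\,d\tau\le C_L\log q.$$
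Poincar\'e's inequality on $B_R$ gives
$$|E_\tau^\pm|\cdot|\{y\in B_R:\pm v_\tau\le0\}|\cdot\Big(\log\frac q{2L}\Big)^p\le C_L\int_{B_R}|\nabla\Theta(\pm v_\tau)|^p\,dy.$$
For one of the two signs the second factor is at least $|B_R|/2$. Hence $E\int_0^1\tilde D_\tau e_\tau\,d\tau\le C_L/\log q$. Together with (\ref{basic}), this provides a deterministic time $\tau_*\in(0,1/2)$ such that
\begin{equation}\label{goodtime}
E[\tilde D_{\tau_*}I_{\tau_*}]\le C,\qquad E[\tilde D_{\tau_*}e_{\tau_*}]\le\frac{C_L}{\log q}.
\end{equation}

\smallskip
\emph{Step 4: The oscillation decreases with high probability.} Let $\tilde c=-L$ if $|E_{\tau_*}^+|\le|E_{\tau_*}^-|$, and $\tilde c=L$ otherwise. Denote the corresponding set of measure $e_{\tau_*}$ by $E_*$. The choice is known at time $\tau_*$. For $\tau\ge\tau_*$ put
$$J_\tau=\int\cosh\big((1+\delta)(v_\tau-\tilde c)\big)\Psi\,dy,\qquad\Psi=e^{-q-|y|}+e^{-(q+2L)\psi}.$$
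This weight satisfies $|\nabla\Psi|\le2m\Psi$. Write now $v=v_{\tau_*}$ and $\varphi=\varphi_{\tau_*}$. We claim that
\begin{equation}\label{Jstar}
J_{\tau_*}\le Ce^{-L/2}\Big(1+\int\varphi^{1+\delta}\Big)+Ce^{3L/2}\int_{E_*}\varphi^{1+\delta}.
\end{equation}
To prove it we use $(1+\delta)L\le L+1$ and the relations
$$e^{(1+\delta)|v|}=\varphi^{1+\delta}e^{(q+L/2)\psi},\qquad e^{(q+L/2)\psi-q-|y|}\le Ce^{L/2-|y|/2},$$
the second of which follows from (\ref{psi}). The second term of $\Psi$ contributes at most
$$e^{L+1}\int\varphi^{1+\delta}e^{-3L\psi/2}\le Ce^{-L/2}\int\varphi^{1+\delta}.$$
For the first term of $\Psi$, the integrand is everywhere at most $Ce^{3L/2-|y|/2}\varphi^{1+\delta}$. This is sufficient on $E_*$, and also outside $B_R$ since $R=4L$. On $B_R\setminus E_*$, the choice of $\tilde c$ gives $|v-\tilde c|\le\max(q,|v|)-L$. There the integrand is at most $Ce^{-L/2}(e^{-|y|}+\varphi^{1+\delta})$. This proves (\ref{Jstar}).

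We have $\|\varphi^{1/p}\|_{W^{1,p}(\R^d)}^p\le CI_{\tau_*}$. Sobolev's inequality therefore gives $\|\varphi\|_{L^1}+\|\varphi\|_{L^{1+1/d}}\le CI_{\tau_*}$. Since $\delta\le1/(2d)$, H\"older's inequality shows that, when $e_{\tau_*}\le1$,
$$\int\varphi^{1+\delta}\le C(1+I_{\tau_*})^2,\qquad\int_{E_*}\varphi^{1+\delta}\le C(1+I_{\tau_*})^2\,e_{\tau_*}^{1/(2d+2)}.$$
Consequently $J_{\tau_*}\le Ce^{-L/4}$ on the event
$$\Omega_*=\big\{I_{\tau_*}\le e^{L/8},\ \ e_{\tau_*}\le e^{-4L(d+1)}\big\},$$
which is determined at time $\tau_*$. Apply (\ref{norm}) on $[\tau_*,\tau_1]$ with $b=1+\delta$, separately for the two values of $\tilde c$. Using also (\ref{goodtime}), we obtain for large $q$
\begin{equation}\label{prop}
E[1_{\Omega_*}\tilde D_{\tau_1}J_{\tau_1}]\le Ce^{-L/4},\qquad E[1_{\Omega_*^c}\tilde D_{\tau_1}]\le Ce^{-L/8}.
\end{equation}

Consider the successor with $\xi=(1+\delta)^{-1}$ and $c'=c+\tilde c\ell$. Its radius is $\rho r$ with $\rho\in[\theta/2,\theta]$. For $|y|\ge1$,
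$$q\psi(y/\rho)\ge q\theta^{-\alpha}\psi(y)\ge(q+2L)\psi(y).$$
For $|y|\le1$ we have $q\psi(y/\rho)\ge q$. So $e^{-q\psi(y/\rho)}\le C\Psi(y)$ everywhere, and the integral in (\ref{adm}) for this successor at time $t'$ is at most $C\theta^{-d}J_{\tau_1}$. By (\ref{prop}) and Markov's inequality,
\begin{equation}\label{fail}
E\big[\tilde D_{\tau_1}1_{\{\Xi>(1+\delta)^{-1}\}}\big]\le C\theta^{-d}e^{-L/8}.
\end{equation}

\smallskip
\emph{Step 5: Choice of the parameters.} As $q\to\infty$, $(1+\delta)^{-q/8}\to e^{-L/16}$. By (\ref{crude}), (\ref{fail}) and the Cauchy--Schwarz inequality,
$$E\big[\tilde D_{\tau_1}\Xi^{q/8}\big]\le(1+\delta)^{-q/8}+C\theta^{-d}e^{-L/16}\le C_1\theta^{m/32-d}=C_1\theta^{\gamma+1}.$$
Here $C_1$ depends only on $d,p,\lambda,K$, and the inequality holds once $q$ is large in terms of $\theta$. We take $\theta=\min(1/2,1/C_1)$ and then choose $q_0$.\qed

\subsection{The proof of the main result: part two}

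Let $n_0=\max(q_0,m)$ and $q=16n$. In case (ii) this ensures $\alpha\le\beta_0$. From now on $C$ may depend on all the parameters listed in Theorem \ref{holder}. Put
$$H=4(1+T)\big(1+\|u_0\|^2+\mu^{p/2}\big).$$
Fix $x_0\in\T^d$ and $\bar t\in(t_*,T]$, and set $s_k=\theta^{pk}\bar t$ and $t_k=\bar t-s_k$.

We first choose a triple of duration $\bar t$ that is admissible at time $t_0=0$. Given $\ell_0$, we must take $r_0=\bar t^{1/p}\ell_0^{1-2/p}$, and the condition $\mu r_0\le\ell_0$ becomes $\ell_0^2\ge\mu^p\bar t$.
\begin{itemize}
\item In case (i), take $\ell_0=H$ and centre $\bar c_0=0$.
\item In case (ii), take $\ell_0=H(\bar t/T)^{\alpha/p}$ and centre $\bar c_0=u_0(x_0)$. Then $r_0^\alpha\le\bar t^{\alpha/p}H^{1/2}$, and so $|u_0(x_0+r_0y)-\bar c_0|\le2\|u_0\|r_0^\alpha|y|^\alpha\le\ell_0\psi(y)$.
\end{itemize}
In both cases $\ell_0^2\ge\mu^p\bar t$, and the exponent in (\ref{adm}) is at most $-q\psi/2$. By (\ref{psi}) the triple is admissible.

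Define $(\ell_{k+1},r_{k+1},\bar c_{k+1})$ to be the successor of $(\ell_k,r_k,\bar c_k)$ that is admissible at time $t_{k+1}$ and has the least $\xi$, breaking ties by a fixed rule. The $k$th triple is $\F_{t_k}$-measurable, takes countably many values, and has duration $s_k$. Proposition \ref{step} therefore gives $E[D_{t_k}\ell_k^{2n}]\le\theta^{\gamma k}\ell_0^{2n}$. We have $D\ge e^{-C_0N}$ and $\theta^{\gamma k}=(s_k/\bar t)^{d+5}$. In case (i), $\bar t\ge t_*>0$. In case (ii), $2n\alpha/p=m/(8p)\ge d+5$. So in both cases
\begin{equation}\label{ell}
E\,\ell_k^{2n}\le CH^{2n}s_k^{d+5}.
\end{equation}

For a cylinder $Q=[\bar t-\rho^2,\bar t]\times B_\rho(x_0)$ define
$$\mathcal O(Q)=\inf_{c\in\R}\ \sup_{\bar t-\rho^2\le t\le\bar t}\ \frac1{|B_\rho|}\int_{B_\rho(x_0)}|u(t,x)-c|\,dx.$$
Suppose first that $\rho^2=s_k$. Since $r_k\le\ell_k$ and $s_k=r_k^p\ell_k^{2-p}$, we have $\rho\le r_k\le\ell_k$. Let $\varphi_\tau$ be the function of Step 1 for the $k$th triple. By Jensen's inequality,
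$$\mathcal O(Q)\le\ell_k\log\Big(Ce^q(\ell_k/\rho)^d\sup_{\tau\le1}\int\varphi_\tau\Big).$$
The last estimate in (\ref{basic}) holds conditionally on $\F_{t_k}$. Hence
$$E[\mathcal O(Q)^n|\F_{t_k}]\le C\ell_k^n\big(1+\log(\ell_k/\rho)\big)^n\le C\rho^{-1}\ell_k^{n+1}.$$
By (\ref{ell}) and H\"older's inequality,
\begin{equation}\label{camp}
E\,\mathcal O(Q)^n\le CH^{n+1}\rho^{d+4}.
\end{equation}
This extends to every $\rho\le\sqrt{\bar t}$ on choosing $k$ with $s_{k+1}<\rho^2\le s_k$.

Let $\rho_j=2^{-j}\sqrt{T-t_*}$. Choose a family $\mathcal Q_j$ of at most $C\rho_j^{-d-2}$ cylinders of radius $\rho_j$ in $[t_*,T]\times\R^d$ such that, modulo periodicity, every cylinder of radius at most $\rho_{j+1}$ in this strip lies in one of them. By (\ref{camp}), the random variable $X$ defined by
$$X^n=\sum_{j\ge0}\sum_{Q\in\mathcal Q_j}\rho_j^{-1}\mathcal O(Q)^n$$
satisfies $EX^n\le CH^{n+1}$. Moreover, $\mathcal O(Q)\le CX\rho^{1/n}$ for every cylinder of radius $\rho\le\rho_1$ in the strip. Campanato's criterion in the parabolic metric now gives a representative of $u$ with
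$$|u(t,x)-u(t',x')|\le CX\big(|t-t'|^{1/2}+|x-x'|\big)^{1/n}.$$
Since $u$ is continuous in $L^2$, this representative agrees with $u(t)$ for every $t\in[t_*,T]$. Theorem \ref{holder} is proved.\qed

\section{Part B}

\subsection{Hypotheses and Main Results}

Let $a,f,g$ be measurable functions of $(t,x,\xi,z)\in Q_T\times\R\times\R^d$. We suppress $(t,x)$, and all conditions are uniform in these variables. Fix $p\ge2$, $\nu\in\{0,1\}$, $\varepsilon_0,\lambda>0$ and $K\ge1$. For $z,z'\in\R^d$ write
$$\varrho=\nu+|z|+|z'|,\qquad\mathsf D=\varrho^{p/2-1}|z-z'|,\qquad\mathsf G=(1+\varrho)^{p/2},$$
with the convention $\varrho^0=1$. The case $\nu=0$, $p>2$ is the degenerate one.
\begin{itemize}
\item[{\bf(H1*)}] (Coercivity) $\ a(\xi,z)\cdot z-\frac{\varepsilon_0^2}2|g(\xi,z)|^2\ge\lambda|z|^p-K(1+\xi^2)$.
\item[{\bf(H2*)}] (Growth) $\ |a(\xi,z)|^{p/(p-1)}+|f(\xi,z)|^2+|g(\xi,z)|^2\le K(1+\xi^2+|z|^p)$.
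\item[{\bf(H3*)}] (Parabolicity in the gradient variable)
$$(a(\xi,z)-a(\xi,z'))\cdot(z-z')-\tfrac{\varepsilon_0^2}2|g(\xi,z)-g(\xi,z')|^2\ge\lambda\mathsf D^2.$$
\item[{\bf(H4*)}] (Local Lipschitz continuity) For each $M$ there is $K_M$ such that, for $|\xi|,|\xi'|\le M$,
\begin{gather*}
|a(\xi,z)-a(\xi',z')|\le K_M\varrho^{p/2-1}\big(\mathsf D+\mathsf G|\xi-\xi'|\big),\qquad|a(\xi,z)|\le K_M\varrho^{p/2-1}\mathsf G,\\
|f(\xi,z)-f(\xi',z')|+|g(\xi,z)-g(\xi',z')|\le K_M\big(\mathsf D+\mathsf G|\xi-\xi'|\big).
\end{gather*}
\end{itemize}
Condition (H3*) compares the coefficients only at the same value of $\xi$. It does not make $u\mapsto\nabla\cdot a(u,\nabla u)$ locally monotone.

Fix $u_0\in C^{\beta_0}(\T^d)$ with $\beta_0\in(0,1]$. For $h\in L^2([0,T],U)$ the skeleton equation is
\begin{equation}\label{skeleton}
\partial_tY^h=\nabla\cdot a(Y^h,\nabla Y^h)+f(Y^h,\nabla Y^h)+g(Y^h,\nabla Y^h)h,\qquad Y^h(0)=u_0.
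\end{equation}

\begin{definition}
A solution of (\ref{spde}) is an adapted process with paths in $C(Q_T)\cap L^p([0,T],W^{1,p})$ that satisfies the equation in the sense of distributions. Solutions of (\ref{skeleton}) are taken in the same space.
\end{definition}

Let $n_0$ be given by Theorem \ref{holder}, and put $\beta=\beta_0/(4n_0)$. Let $\mathcal E$ be the closure of $C^\infty(Q_T)$ in the norm
$$\|v\|_{\mathcal E}=\|v\|_{C^\beta(Q_T)}+\|\nabla v\|_{L^p(Q_T)}.$$
This is a separable Banach space, and it contains $C^{2\beta}(Q_T)\cap L^p([0,T],W^{1,p})$.

\begin{theorem}\label{wp}
Assume (H1*)--(H4*). For each $\varepsilon\in(0,\varepsilon_0]$, equation (\ref{spde}) has a pathwise unique, probabilistically strong solution $u^\varepsilon$. For each $h\in L^2([0,T],U)$, equation (\ref{skeleton}) has a unique solution $Y^h$. Both have paths in $C^{2\beta}(Q_T)$.
\end{theorem}

\begin{theorem}\label{ldp}
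Assume (H1*)--(H4*). Then $\{u^\varepsilon\}$ satisfies the LDP on $\mathcal E$ with the rate function
$$I(v)=\inf\Big\{\frac12\int_0^T|h|^2dt:\ h\in L^2([0,T],U),\ Y^h=v\Big\},\qquad\inf\emptyset=\infty.$$
\end{theorem}

\begin{remark}
If (H1*) and (H2*) hold without the terms $\xi^2$, then every solution in $C([0,T],L^2)\cap L^p([0,T],W^{1,p})$ is continuous, by Theorem \ref{holder}. In that case uniqueness holds in the usual variational class.
\end{remark}

\subsection{A priori estimates and stability}

For $M\ge1$, let $a^M,f^M,g^M$ be the coefficients with $\xi$ replaced by $\max(-M,\min(\xi,M))$. Given $\varepsilon\in[0,\varepsilon_0]$, $h\in\mathcal A_N$ and a predictable random field $\hat u$, consider
\begin{equation}\label{frozen}
du=\big[\nabla\cdot a^M(\hat u,\nabla u)+f^M(\hat u,\nabla u)+g^M(\hat u,\nabla u)h\big]dt+\varepsilon g^M(\hat u,\nabla u)\,dW,\qquad u(0)=u_0.
\end{equation}
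When $\hat u=u$ we call (\ref{frozen}) the \emph{truncated equation}.

\begin{lemma}\label{apriori}
Every solution of (\ref{frozen}) in the class of Subsection 3.1 satisfies
\begin{equation}\label{bounds}
E\|u\|_{C^{2\beta}(Q_T)}\le C_NM^2,\qquad E\int_{Q_T}|\nabla u|^p\le C_{N,M},
\end{equation}
uniformly in $\varepsilon$, $h$ and $\hat u$. For solutions of the truncated equation, $P(\sup_{Q_T}|u|\ge M)\to0$ as $M\to\infty$, uniformly in $\varepsilon\in[0,\varepsilon_0]$ and $h\in\mathcal A_N$.
\end{lemma}

\pf Conditions (H1) and (H2) hold with $\mu^p=K(1+M^2)$ and $\zeta=\sqrt K(1+|h|)$. So (\ref{bounds}) follows from Theorem \ref{holder} with $n=n_0/\beta_0$, and from Lemma \ref{energy}.

Now let $\hat u=u$, $k\ge2$ and $\Phi(\xi)=(1+\xi^2)^{k/2}$. Formula (\ref{ito}) applies to $\Phi$ because $u$ has bounded paths. We have $(1+\xi^2)\Phi''+\Phi'^2/\Phi''\le C_k\Phi$. By (H1*), (H2*) and Young's inequality, the drift of $\int_{\T^d}\Phi(u)$ is at most $C_k(1+|h|^2)\int_{\T^d}\Phi(u)$, with $C_k$ independent of $M$. Hence
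$$P\big(\sup_t\|u(t)\|_{L^k}>y\big)\le C_{k,N}\,y^{-k}.$$
Choose $k$ so that $\vartheta=d/(d+2\beta k)\le1/4$, and recall the interpolation inequality $\|v\|_\infty\le C\|v\|_{L^k}^{1-\vartheta}\|v\|_{C^{2\beta}}^\vartheta$ on $\T^d$. Together with (\ref{bounds}), it shows that for $y\ge1$ we have $\sup|u|\le CyM^{1/2}$ outside an event of probability $C_N/y$. Take $y=M^{1/4}$.\qed

The next lemma takes the place of local monotonicity.

\begin{lemma}\label{stab}
Fix $M$ and $N$. For each $j$, let $u_1^j$ and $u_2^j$ be continuous solutions of (\ref{frozen}) up to a stopping time $\tau_j\le T$, with data $(\hat u_1^j,\varepsilon_1^j)$ and $(\hat u_2^j,\varepsilon_2^j)$ and with a common control $h^j\in\mathcal A_N$. Put
$$w^j=u_1^j-u_2^j,\qquad e^j=|\varepsilon_1^j-\varepsilon_2^j|+|\hat u_1^j-u_1^j|+|\hat u_2^j-u_2^j|.$$
Suppose that the stopped processes $u_i^j(\cdot\wedge\tau_j)$ are tight in $C(Q_T)$, and that
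$$\int_0^{\tau_j}\!\!\int_{\T^d}\big(1+|\nabla u_1^j|+|\nabla u_2^j|\big)^p(e^j)^2\to0\quad\text{in probability.}$$
Then $\ \sup_{t\le\tau_j}\|w^j(t)\|_{L^2}^2+\int_0^{\tau_j}\!\int_{\T^d}|\nabla w^j|^p\to0$ in probability.
\end{lemma}

\pf We omit the index $j$. Write $du_i=(\nabla\cdot A_i+F_i)dt+B_i\,dW$, and let $\tilde A=A_1-A_2$, $\tilde F=F_1-F_2$ and $\tilde B=B_1-B_2$. Evaluate $\varrho,\mathsf D,\mathsf G$ at $(\nabla u_1,\nabla u_2)$, and put $\mathsf S=\mathsf D+\mathsf G(|w|+e)$. In this proof $C$ depends only on $M$ and the constants in the hypotheses. By (H2*) and (H4*),
\begin{equation}\label{diff}
\begin{aligned}
|\tilde A|&\le C\varrho^{p/2-1}\mathsf S,&\quad|\tilde B|&\le C\mathsf S,&\quad|\tilde F|&\le C(1+|h|)\mathsf S,\\
|A_i||\nabla w|&\le C\mathsf G\mathsf D,&|B_i|&\le C\mathsf G,&|F_i|&\le C(1+|h|)\mathsf G.
\end{aligned}
\end{equation}
Replacing $(\hat u_2,\varepsilon_2)$ by $(\hat u_1,\varepsilon_1)$ changes $A_2$ by at most $C\varrho^{p/2-1}\mathsf G(|w|+e)$, and $B_2$ by at most $C\mathsf G(|w|+e)$. So (H3*) and Young's inequality give
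\begin{equation}\label{mono}
\tilde A\cdot\nabla w-\tfrac12|\tilde B|^2\ge\tfrac\lambda2\mathsf D^2-C\mathsf G^2(w^2+e^2).
\end{equation}

Let $\Lambda\ge1$ be a constant to be fixed below, and let $\eta,H>0$. For $t\in[k\eta,(k+1)\eta)$, let $\bar u_i(t)$ be the mollification of $u_i(k\eta)$ at spatial scale $\eta$. Put
$$v_i=u_i-\bar u_i,\qquad\phi=1+\Lambda(v_1^2+v_2^2).$$
Let $\sigma$ be the minimum of $\tau$ and the first time at which $\|u_i\|_\infty>H$ or $\|v_i\|_\infty>1/\Lambda$ for some $i$. Before $\sigma$ we have $\Lambda|v_i|\le1$, $1\le\phi\le3$ and $|\nabla\bar u_i|\le C'$. Here and below $C'$ may also depend on $\Lambda,\eta,H$.

On each interval of the grid, and before $\sigma$, It\^o's formula for $\int w^2\phi\,dx$ follows by mollification, as in (\ref{ito}). The drift is the integral over $\T^d$ of $T_1+T_2+T_3+T_4$, where
\begin{align*}
T_1&=-2\phi\big(\tilde A\cdot\nabla w-\tfrac12|\tilde B|^2\big),\\
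T_2&=-2\Lambda w^2\sum_i\big(A_i\cdot\nabla v_i-\tfrac12|B_i|^2\big),\\
T_3&=-4\Lambda w\sum_iv_i\big(\tilde A\cdot\nabla v_i+A_i\cdot\nabla w-(\tilde B,B_i)_U\big),\\
T_4&=2w\phi\tilde F+2\Lambda w^2\sum_iv_iF_i.
\end{align*}
By (\ref{mono}),
$$T_1\le-\lambda\mathsf D^2+C\mathsf G^2(w^2+e^2).$$
By (H1*) and (H2*), $A_i\cdot\nabla v_i-\frac12|B_i|^2\ge\frac\lambda2|\nabla u_i|^p-C'$. So for some $c=c(p,\lambda)>0$,
$$T_2\le-c\Lambda\mathsf G^2w^2+C'w^2.$$
Young's inequality gives $\varrho^{p/2-1}|\nabla v_i|\le2\mathsf G+C'$. Using (\ref{diff}) and $\Lambda|v_i|\le1$, we get
$$T_3+T_4\le C|w|\big(\mathsf G+C'+|h|\big)\mathsf S\le\tfrac\lambda2\mathsf D^2+C\mathsf G^2(w^2+e^2)+C'(1+|h|^2)w^2.$$
The constants $C$ do not depend on $\Lambda$. We fix $\Lambda$ so large that $T_2$ absorbs all the terms $C\mathsf G^2w^2$. Since $\mathsf D^2\ge|\nabla w|^p$, this leaves
\begin{equation}\label{gron}
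d\int w^2\phi+\frac\lambda2\int|\nabla w|^p\,dt\le C'(1+|h|^2)\int w^2\phi\,dt+C\int\mathsf G^2e^2\,dt+d\mathsf M_t,
\end{equation}
where $\mathsf M$ is a continuous local martingale.

Multiply (\ref{gron}) by $\exp(-C'\int_0^t(1+|h|^2))$, which is bounded below by a deterministic constant. Stop when $\int_0^t\!\int\mathsf G^2e^2$ reaches a small threshold, and use the maximal inequality for nonnegative supermartingales. This shows the following. If $\|w\|_{L^2}\to0$ in probability at the start of a grid interval, then the conclusion of the lemma holds on that interval, up to $\sigma$. Now $w(0)=0$, the number of intervals does not depend on $j$, and $w^2\le w^2\phi\le3w^2$. By induction the conclusion holds on $[0,\sigma]$.

Finally, by tightness, $\sup_jP(\sigma_j<\tau_j)$ is arbitrarily small when $H$ is large and $\eta$ is small.\qed

We record two consequences.

First, \emph{uniqueness holds up to stopping times}. Two continuous solutions with the same $\varepsilon$ and $h$ solve the same truncated equation until one of them reaches $M$ in absolute value. Lemma \ref{stab}, applied to a constant sequence with $e=0$, shows that they agree until then. Letting $M\to\infty$ gives the uniqueness statements in Theorem \ref{wp}. The same argument gives uniqueness for each truncated equation.

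Second, suppose that $\tau_j=T$ and $\sup_{Q_T}e^j\to0$ in probability. Then (\ref{bounds}) verifies the assumptions of Lemma \ref{stab}. Interpolating between $L^2(Q_T)$ and $C^{2\beta}(Q_T)$, we conclude that
\begin{equation}\label{conv}
\|u_1^j-u_2^j\|_{\mathcal E}\to0\quad\text{in probability.}
\end{equation}

\subsection{Existence of solutions and skeleton equations}

\begin{lemma}\label{exist}
If $h$ is bounded and deterministic and $\varepsilon\in[0,\varepsilon_0]$, then the truncated equation has a probabilistically strong solution.
\end{lemma}

\pf Divide $[0,T]$ into $j$ equal intervals. We solve (\ref{frozen}) on them successively, taking for $\hat u$ the value of the solution at the left endpoint. On each interval the coefficients depend on the unknown only through its gradient. So we may solve first for its mean-zero part, and then find the mean by integration.

On the mean-zero subspaces of $W^{1,p}\subset L^2$, the frozen coefficients are hemicontinuous by (H4*), weakly monotone by (H3*) and (H4*), coercive by (H1*) and (H2*), and of growth $p-1$ by (H2*). Under these four conditions the theorem of Krylov and Rozovskii \cite{KR}, which allows random coefficients, gives a unique solution; see \cite[Theorem 4.2.4]{LR}.

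Call the resulting process $u^j$. By (\ref{bounds}),
$$\sup_{Q_T}|\hat u^j-u^j|\le(T/j)^{2\beta}\|u^j\|_{C^{2\beta}}\to0\quad\text{in probability.}$$
Applying (\ref{conv}) to any two subsequences shows that $(u^j)$ is Cauchy in probability in $\mathcal E$. By (H2*) and (H4*), the terms $a^M$, $f^M$ and $g^M$ in (\ref{frozen}) converge in probability in $L^{p/(p-1)}(Q_T)$, $L^2(Q_T)$ and $L^2(Q_T,U)$, respectively. So the limit solves the truncated equation.\qed

\begin{lemma}\label{weak}
For every $h\in L^2([0,T],U)$, the truncated equation with $\varepsilon=0$ has a unique solution $Y^{h,M}$. If $h_j\in S_N$ and $h_j\to h$ weakly, then $Y^{h_j,M}\to Y^{h,M}$ in $\mathcal E$.
\end{lemma}

\pf Let $h_j\in S_N$ converge weakly to $h$, and suppose that the solutions $Y_j$ with controls $h_j$ exist. By (\ref{bounds}), every subsequence has a further subsequence that converges in $C^\beta(Q_T)$. Along it, put $w=Y_i-Y_j$. The chain rule for $\|w\|_{L^2}^2$ and (\ref{mono}) give
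$$\frac\lambda2\int_{Q_T}|\nabla w|^p\le C\|w\|_\infty^2\int_{Q_T}\mathsf G^2+C\|w\|_\infty\int_{Q_T}(1+|h_i|+|h_j|)\mathsf G.$$
By (\ref{bounds}) the right side tends to zero as $i,j\to\infty$. So the subsequence converges in $\mathcal E$ to some $Y$. Since $g^M(Y_j,\nabla Y_j)$ converges strongly in $L^2$ and $h_j$ converges weakly, $Y$ solves the truncated equation with control $h$. By uniqueness the whole sequence converges.

Taking bounded controls $h_j\to h$ and using Lemma \ref{exist} proves existence for every $h$. The argument above then applies to arbitrary $h_j\in S_N$.\qed

\noindent{\bf Proof of Theorem \ref{wp}}. Uniqueness was proved after Lemma \ref{stab}. Let $u^{\varepsilon,M}$ solve the truncated equation with $h=0$. By uniqueness up to stopping times, $u^{\varepsilon,M}$ and $u^{\varepsilon,M'}$ agree for $M'\ge M$ until their absolute value reaches $M$. By Lemma \ref{apriori}, the probability that this happens by time $T$ tends to zero as $M\to\infty$. So these processes define a solution $u^\varepsilon$ of (\ref{spde}), and
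\begin{equation}\label{agree}
u^\varepsilon=u^{\varepsilon,M}\quad\text{a.s. on }\Big\{\sup_{Q_T}|u^{\varepsilon,M}|<M\Big\}.
\end{equation}
For the deterministic functions $Y^{h,M}$, Lemma \ref{apriori} gives $M_N$ such that $\sup|Y^{h,M}|<M$ for all $h\in S_N$ and $M\ge M_N$. Hence (\ref{skeleton}) is solved by
\begin{equation}\label{agree2}
Y^h=Y^{h,M},\qquad h\in S_N,\quad M\ge M_N.
\end{equation}
The H\"older regularity follows from (\ref{bounds}).\qed

\subsection{The proof of the main result}

We now prove Theorem \ref{ldp}. By strong existence and pathwise uniqueness, there are measurable maps $\mathcal G^\varepsilon$ and $\mathcal G^{\varepsilon,M}$ into $\mathcal E$ that produce $u^\varepsilon$ and $u^{\varepsilon,M}$ from any cylindrical Wiener process. Put $\mathcal G^0(\int_0^\cdot h)=Y^h$, and let $\mathcal G^0$ vanish on all other paths. Lemma \ref{weak} and (\ref{agree2}) show that $\mathcal G^0$ is measurable and satisfies condition (b) of Theorem \ref{criterion}.

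To verify condition (a), let $h^\varepsilon\in\mathcal A_N$ and $M\ge M_N$. Let $X^\varepsilon$ and $X^{\varepsilon,M}$ be the images of $W+\varepsilon^{-1}\int_0^\cdot h^\varepsilon$ under $\mathcal G^\varepsilon$ and $\mathcal G^{\varepsilon,M}$. By Girsanov's theorem, $X^{\varepsilon,M}$ solves the truncated equation with intensity $\varepsilon$ and control $h^\varepsilon$. The two measures involved are equivalent, so (\ref{agree}) also holds for $X^\varepsilon$ and $X^{\varepsilon,M}$.

The process $Y^{h^\varepsilon}$ is adapted, because by uniqueness its restriction to $[0,t]$ depends only on the control on $[0,t]$. It solves the truncated equation with the same control and with intensity $0$. Hence (\ref{conv}) applies with $e=\varepsilon$, and $\|X^{\varepsilon,M}-Y^{h^\varepsilon}\|_{\mathcal E}\to0$ in probability. For every $\eta>0$ we obtain
$$\limsup_{\varepsilon\to0}P\big(\|X^\varepsilon-Y^{h^\varepsilon}\|_{\mathcal E}>\eta\big)\le\sup_{\varepsilon\le\varepsilon_0}P\Big(\sup_{Q_T}|X^{\varepsilon,M}|\ge M\Big).$$
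By Lemma \ref{apriori} the right side tends to zero as $M\to\infty$. This proves (a), and Theorem \ref{criterion} gives the LDP.\qed

\section{Applications}

The first example uses Part A alone. The other two use Part B, with $u_0$ H\"older continuous.

\begin{example}{\rm(Linear equations with rough transport noise). Consider
$$du=\big[\nabla\cdot(a\nabla u+b)+f\big]dt+\sum_k(\sigma_k\cdot\nabla u+g_k)\,dW^k.$$
Let all coefficients be predictable and bounded, with $(\sigma_k)$ and $(g_k)$ bounded in $\ell^2$. Assume that for some $\lambda_0>0$,
$$az\cdot z-\frac12\sum_k(\sigma_k\cdot z)^2\ge\lambda_0|z|^2,\qquad z\in\R^d.$$
Young's inequality gives (H1) and (H2) with $p=2$. So the variational solution with bounded initial data is H\"older continuous for positive times. For every large $n$, its $C^{1/(2n)}$ seminorm on $[t_*,T]\times\T^d$ has a finite $n$th moment. No continuity, differentiability or divergence condition is imposed on $\sigma_k$.}
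\end{example}

\begin{example}{\rm(Convection diffusion equation with gradient noise). Consider
$$du=\nabla\cdot\big[a(x,u)\nabla u+b(u)\big]dt+\varepsilon g(x,u,\nabla u)\,dW.$$
Let the matrix $a$ be bounded, measurable in $x$ and locally Lipschitz in $u$ uniformly in $x$, with $az\cdot z\ge\lambda_0|z|^2$. Let $b$ be Lipschitz. Assume that $|g(x,\xi,0)|\le C(1+|\xi|)$ and that, for $|\xi|,|\xi'|\le M$,
$$|g(x,\xi,z)-g(x,\xi',z')|\le L_g|z-z'|+K_M(1+|z|+|z'|)|\xi-\xi'|.$$
Then (H1*)--(H4*) hold with $p=2$ whenever $\varepsilon_0^2L_g^2<2\lambda_0$. This is the usual stochastic parabolicity condition. The equation is therefore globally well-posed in that whole range, and it satisfies the LDP on $\mathcal E$. Possible noise terms include $\sum_k\sigma_k(x,u)\cdot\nabla u\,dW^k$ and $\sqrt{1+|\nabla u|^2}\,dW^1$.}
\end{example}

\begin{remark}
For this equation, \cite{DZZ} and \cite[Section 5]{PSZZ} consider noise that does not depend on $\nabla u$. The quasilinear application in \cite{ASV} concerns linear transport noise with regular coefficients.
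\end{remark}

\begin{example}{\rm($p$-Laplace equation with solution-dependent coefficients). For $p\ge2$ consider
$$du=\nabla\cdot\big(a(x,u)|\nabla u|^{p-2}\nabla u\big)dt+\varepsilon\big(\sigma(x,u)|\nabla u|^{p/2}+\sigma_0(x,u)\big)dW.$$
Let the scalar $a$ be bounded above and below by positive constants, let $\sigma$ be bounded, and let $\sigma_0$ have linear growth in $u$. Suppose that all three are measurable in $x$ and locally Lipschitz in $u$, uniformly in $x$. With $\nu=0$ we have the elementary inequalities
$$\big(|z|^{p-2}z-|z'|^{p-2}z'\big)\cdot(z-z')\ge c_p\mathsf D^2,\qquad\big||z|^{p/2}-|z'|^{p/2}\big|\le\frac p2\,\mathsf D.$$
They give (H1*)--(H4*) whenever $\varepsilon_0^2p^2\sup|\sigma|^2<8c_p\inf a$. So Theorems \ref{wp} and \ref{ldp} apply. The case $a=\sigma=1$, $\sigma_0=0$ is the periodic version of the $p$-Laplace example in \cite{PSZZ}, where the LDP is stated in $C([0,T],L^2)$.}
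\end{example}

\begin{remark}
We have not treated boundary value problems, systems, or the singular range $1<p<2$. The restriction $p\ge2$ is used in an essential way in (\ref{layers}).
\end{remark}

\end{document}
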